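# The Koch–Tataru theorem in an infinite cylinder, with slip or no-slip boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** K. Abe proved local well-posedness of the Navier–Stokes equations in a circular cylinder with the Neumann boundary condition, for data in $L^q$, $3\le q<\infty$. We prove well-posedness for data in the Koch–Tataru space $BMO^{-1}$, with no decay along the axis and with arbitrary flux. Small data give global solutions that converge uniformly and exponentially to the parallel flow. The proof covers Neumann, Navier and no-slip conditions and general smooth cross-sections. It also applies to bounded domains and the half-space.

## 1. Introduction

We consider
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0\quad\text{in }\Omega\times(0,T),\qquad u|_{t=0}=a. \tag{1.1}$$
The main case is a cylinder $\Omega=\Sigma\times\mathbb R$, where $\Sigma\subset\mathbb R^2$ is a smooth bounded domain. We also allow $\Omega$ to be a smooth bounded domain of $\mathbb R^3$, or the half-space. The boundary condition is one of the following.

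- **(N)** $u\cdot n=0$ and $\operatorname{curl}u\times n=0$.
- **(S)** $u\cdot n=0$ and $[(\nabla u+\nabla u^{T})n+\gamma u]_{\tan}=0$, with a constant $\gamma\ge0$.
- **(D)** $u=0$.

### 1.1 Previous results

Abe [A, Theorem 1.1] treats (N) with $\Sigma$ the unit disc. For $a\in L^q_\sigma$, $3\le q<\infty$, he obtains a unique local solution in $C([0,T];L^q)\cap C^\infty(\overline\Omega\times(0,T])$. Hobus and Saal [HS] extended the local $L^q$ theory, $q<\infty$, to partial slip conditions on a wide class of uniform $C^{2,1}$ domains.

For (D) in cylinders, the Stokes semigroup was studied in $L^q$ by Farwig and Ri [FR], and in $C_{0,\sigma}$ by Abe, Giga, Schade and Suzuki [AGSS]. Pileckas [Pi] constructed flows in weighted Sobolev spaces that approach Poiseuille flow at infinity. Non-decaying flows are known in two-dimensional strips [AZ], and in the half-space for data in $L^q_{\rm uloc}$ [MMP]. In bounded domains and the half-space, the critical theory reaches the Besov spaces $B^{-1+3/q}_{q,\infty}$ with $q<\infty$; see Amann [Am] and also [CJ].

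In $\mathbb R^3$, Koch and Tataru [KT] proved well-posedness in the larger space $BMO^{-1}$. Without boundary, this is the natural limit of the theory: there is norm inflation in $\dot B^{-1}_{\infty,\infty}$ [BP], and uniqueness fails for large $BMO^{-1}$ data [CP]. I know of no earlier version of the Koch–Tataru theorem for a curved boundary, or for (D) in any domain with boundary.

### 1.2 New results

Functions on $\Omega$ are extended by zero. For a vector distribution $a$ on $\mathbb R^3$ and $0<R\le\infty$, put
$$[a]_R=\sup\big\{r^{-3/2}|\langle a,\varphi\rangle| :\ x\in\mathbb R^3,\ 0<r\le R,\ \varphi\in C_c^\infty(B(x,r)),\ \|\nabla\varphi\|_{L^2}\le1\big\}.$$
Let $\mathcal B$ be the space of real $a$ supported in $\overline\Omega$ with $[a]_\infty<\infty$. Let $\mathcal B_\sigma$ be the subspace on which $\operatorname{div}a=0$ in $\mathbb R^3$. This condition encodes $a\cdot n=0$.

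By Lemma 2.1, $[a]_R$ is controlled by the Koch–Tataru norm at scales up to $R$. Thus $\mathcal B$ contains every element of $BMO^{-1}(\mathbb R^3)$ supported in $\overline\Omega$.

In a cylinder, each $a\in\mathcal B_\sigma$ has a flux $\mathfrak f$, defined by $\langle a,\phi(x_3)e_3\rangle=\mathfrak f\int\phi$ for $\phi\in C_c^\infty(\mathbb R)$. Indeed, the left side vanishes when $\phi$ is the derivative of a test function. Let $P$ be the parallel flow with this flux:

- For (N), and for (S) with $\gamma=0$, $P$ is a multiple of $e_3$.
- Otherwise $P$ is a multiple of $\phi_0(x_1,x_2)e_3$. Here $-\Delta\phi_0=1$ in $\Sigma$, with $\phi_0=0$ on $\partial\Sigma$ for (D) and $\partial_n\phi_0+\gamma\phi_0=0$ for (S).

Then $\|P\|_\infty\le C[a]_\infty$. For the other domains we set $P=0$.

Write $\Omega(x,r)=\Omega\cap B(x,r)$ and
$$\|u\|_{X_T}=\sup_{0<t<T}\sqrt t\,\|u(t)\|_\infty+\sup_{x\in\overline\Omega,\ r^2\le T}\Big(r^{-3}\int_0^{r^2}\!\!\int_{\Omega(x,r)}|u|^2\Big)^{1/2}.$$
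A *mild solution* is a field $u\in X_T$ satisfying
$$u(t)=P+S(t)(a-P)+\int_0^t\mathcal K(t-s)(u\otimes u)(s)\,ds. \tag{1.2}$$
Here $S(t)=e^{-tA}\mathbb P$ is the Stokes semigroup, and $\mathcal K(t)=(\nabla S(t))^*$ is the weak form of $-S(t)\operatorname{div}$. Section 5 extends both to non-decaying arguments through their kernels.

**Theorem 1 (local well-posedness).** For each domain and boundary condition above there are $\varepsilon,\varepsilon_1,c,C>0$ with the following property. Let $a\in\mathcal B_\sigma$ satisfy $[a]_R\le\varepsilon$ for some $R\in(0,1]$, and let $T=cR^2(1+[a]_\infty)^{-16}$.

1. There is a mild solution with $\|u\|_{X_T}\le\varepsilon_1$. It is the only mild solution in $X_T$ with $\lim_{\tau\to0}\|u\|_{X_\tau}\le\varepsilon_1$. For two such data, $\|u-\tilde u\|_{X_T}\le C[a-\tilde a]_\infty$ on the common interval.
2. The field $u$ and an associated pressure belong to $C^\infty(\overline\Omega\times(0,T])$. They satisfy the equations and the boundary condition classically. In a cylinder, $u(t)$ has flux $\mathfrak f$. Moreover $\int u(t)\cdot\varphi\to\langle a,\varphi\rangle$ as $t\to0$, for every divergence-free $\varphi\in C_c^\infty(\overline\Omega)$ satisfying the boundary condition.
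3. In the setting of [A], every $a\in L^q_\sigma$ with $3\le q<\infty$ satisfies the hypothesis, and $u\in C([0,T];L^q)$.

**Theorem 2 (global well-posedness).**

(a) Let $\Omega$ be a cylinder or a bounded domain. Suppose that the bottom $\mu$ of the spectrum of $A$ on $L^2_\sigma$ is positive. This holds for (D), for (S) with $\gamma>0$, and for (N) in a cylinder with $\Sigma$ simply connected. For each $\nu\in(0,\mu)$ there is $\varepsilon_\nu>0$ such that, if $a\in\mathcal B_\sigma$ and $[a]_\infty\le\varepsilon_\nu$, the solution is global and smooth, and
$$\|u(t)-P\|_\infty\le C_\nu(1+t^{-1/2})e^{-\nu t}[a-P]_\infty\qquad(t>0).$$
For (N) in a cylinder it suffices that $[a-P]_\infty\le\varepsilon_\nu$, so the flux may be arbitrarily large.

(b) In the half-space with (D) or (N), if $a\in\mathcal B_\sigma$ and $[a]_\infty$ is small, the solution is global and smooth, and $\|u\|_{X_\infty}\le C[a]_\infty$.

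Both theorems apply in Abe's setting. There, Theorem 1 admits all divergence-free tangential fields in $L^\infty$, or in $L^q_{\rm uloc}$ with $q>3$, of any size. Theorem 2 admits $a=\operatorname{curl}\Psi$ for every measurable $\Psi$ supported in $\overline\Omega$ with $\|\Psi\|_\infty$ small. Such data need not decay and need not be functions.

As in [KT] and [A, Theorem 5.2], uniqueness refers to the integral equation. Some restriction is necessary, since $u=g(t)e_3$, $p=-g'(t)x_3$ solves the problem with (N) in a cylinder. In the half-space $\mathcal B$ contains no nonzero constants, so there our results complement [MMP].

### 1.3 Method

The proof in [KT] uses the explicit Oseen kernel and the commutation of derivatives with the semigroup. We replace these by two ingredients.

- The Green tensor decays slowly, but its gradient gains a factor of the distance to the wall. Weighted $L^2$ estimates capture this gain, and it makes the gradient integrable (Sections 3 and 4).
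- The local part of the bilinear estimate follows from $L^2$ maximal regularity and an inequality that involves no boundary condition (Lemma 5.2).

The weighted estimates are in the spirit of Davies's method; see [To] and [AZ] for related Stokes estimates. The near/far splitting is from [KT]. The use of maximal regularity and Carleson duality in this problem is due to Auscher and Frey [AF].

## 2. Preliminaries

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$, and $d=\operatorname{dist}(\cdot,\partial\Omega)$. Constants depend only on $\Omega$, the boundary condition, and the exponents and orders of differentiation involved. Fix $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. Put $\chi_{z,r}=\chi((\cdot-z)/r)$.

Let $r_\Omega=1+\sup_\Omega d$, which is infinite only for the half-space. For $x\in\overline\Omega$, all $s,R>0$ and $0<r\le r_\Omega$, our domains satisfy
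$$|\{y\in\Omega(x,R):d(y)<s\}|\le CsR^2,\qquad |\Omega(x,r)|\ge cr^3. \tag{2.1}$$

### The Stokes operator

Let $\mathbb Q$ be the orthogonal projection of $L^2(\Omega)$ onto gradients. Put $\mathbb P=I-\mathbb Q$ and $L^2_\sigma=\mathbb PL^2$. Fields in $L^2_\sigma$ are divergence-free and tangential. In a cylinder they have zero flux, because they are orthogonal to the gradients $\phi(x_3)e_3$. Divergence-free tangential $H^1$ fields of bounded support belong to $L^2_\sigma$.

Let $V=H^1\cap L^2_\sigma$ for (N) and (S), and $V=H_0^1\cap L^2_\sigma$ for (D). Put
$$\mathcal E(u,v)=(\nabla u,\nabla v)+\int_{\partial\Omega}\Lambda u\cdot\bar v,$$
where $\Lambda=\nabla n$, $\gamma I-\nabla n$ and $0$ for (N), (S) and (D) respectively. On $V$, $\mathcal E(u,u)$ equals $\|\operatorname{curl}u\|^2$ for (N), and $\frac12\|\nabla u+\nabla u^T\|^2+\gamma\|u\|^2_{L^2(\partial\Omega)}$ for (S). The Stokes operator $A\ge0$ is the self-adjoint operator on $L^2_\sigma$ associated with $(\mathcal E,V)$.

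### Classical facts

We use the following four facts. The constants are uniform because the boundary is uniformly smooth.

**(F1) Extension and traces.** There is an extension operator $E$ bounded on every $H^k$, $k\ge0$. For $s>0$,
$$\|f\|_{L^2(\partial\Omega)}^2+s^{-1}\|f\|^2_{L^2(d<s)}\le C\|f\|\|f\|_{H^1}.$$

**(F2) Gaffney's inequality.** If $f$, $\operatorname{curl}f$ and $\operatorname{div}f$ are in $L^2$ and $f\cdot n=0$, then $f\in H^1$ and
$$\|f\|_{H^1}\le C(\|\operatorname{curl}f\|+\|\operatorname{div}f\|+\|f\|).$$

**(F3) Bogovskiĭ's correction** [G, III.3]. There are $r_0,C_0>0$ with the following property. Let $f\in H^1(\Omega)$ be tangential and supported in $B(y,r)$, with $y\in\overline\Omega$ and $r\le r_0$. Since $\int\operatorname{div}f=0$, there is $\mathcal Rf\in H_0^1(\Omega)$, supported in $B(y,C_0r)$, with
$$\operatorname{div}\mathcal Rf=\operatorname{div}f,\qquad r^{-1}\|\mathcal Rf\|+\|\nabla\mathcal Rf\|\le C\|\operatorname{div}f\|.$$

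**(F4) Stationary Stokes regularity** ([G, IV.4–5], [SS], [BdV], [ADN]). Let $z\in H^1_{\rm loc}(\overline\Omega)$ be divergence-free and tangential, with zero trace in case (D). Suppose $\mathcal E(z,\varphi)=(f,\varphi)$ for all $\varphi\in V$ of bounded support, where $f\in H^k_{\rm loc}(\overline\Omega)$. Then $z$ satisfies the boundary condition, $-\Delta z+\nabla p=f$ for some $p$, and
$$\|z\|_{H^{k+2}(\Omega(y,1))}\le C\big(\|f\|_{H^k(\Omega(y,2))}+\|z\|_{H^1(\Omega(y,2))}\big).$$

For $0<\rho\le1$ write $\|f\|_{H^k_\rho}^2=\sum_{j\le k}\rho^{2j}\|\nabla^jf\|^2$. Summing (F4) over a covering gives $D(A^k)\subset H^{2k}$. The spectral theorem and interpolation then give
$$\|t^l\partial_t^lS(t)f\|_{H^k_\rho}\le C\|f\|,\qquad \rho=\sqrt t\le1. \tag{2.2}$$
The Gagliardo–Nirenberg inequality, applied to $\chi_{y,\rho/2}f$, gives for $k\ge2$
$$|f(y)|\le C\rho^{-3/2}\|f\|_{L^2(\Omega(y,\rho))}^{\theta}\|f\|_{H^k_\rho(\Omega(y,\rho))}^{1-\theta},\qquad\theta=1-\frac3{2k}. \tag{2.3}$$

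### The data space

**Lemma 2.1.** For a tempered distribution $a$:

1. $[a]_R^2\le C\sup_{x,\,r\le R}r^{-3}\int_0^{r^2}\int_{B(x,r)}|e^{t\Delta}a|^2$.
2. $[a]_R\le C\sup_x\|a\|_{L^3(B(x,R))}$.
3. $[\chi_{z,s}a]_R\le C[a]_R$ for all $z,s$.
4. If $a$ is supported in a closed cylinder $\overline\Omega$, then $[a]_\infty\le C[a]_1$.

*Proof.* Let $\varphi\in C_c^\infty(B(x,r))$ with $\|\nabla\varphi\|_{L^2}\le1$.

(1) Put $\Psi=(1-t/r^2)\chi_{x,r}e^{t\Delta}\varphi$. The heat energy identity and Poincaré's inequality bound $(\partial_t+\Delta)\Psi$ in $L^2(\mathbb R^3\times(0,r^2))$ by $C$. Now apply Cauchy–Schwarz to
$$\langle a,\varphi\rangle=-\int_0^{r^2}\!\!\int e^{t\Delta}a\cdot(\partial_t+\Delta)\Psi.$$

(2) and (3) follow from Hölder's inequality, $\|\varphi\|_{L^6}\le C$ and $\|\nabla\chi_{z,s}\|_{L^3}=C$.

(4) For $r\ge1$, cover $\overline\Omega\cap\overline{B(x,r)}$ by at most $Cr$ unit balls. A partition of unity gives $|\langle a,\varphi\rangle|\le Cr[a]_1$. ∎

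An element $a\in\mathcal B$ extends by continuity to compactly supported fields in $H^1(\mathbb R^3)$. It annihilates those that vanish in $\Omega$, since they are limits of test fields supported outside $\overline\Omega$. Hence $a$ acts on fields $\psi\in H^1(\Omega)$ of bounded support. If $\psi$ is supported in $B(z,r)$ with $r\le r_\Omega$, the extension $\chi_{z,r}E\psi$ shows that
$$|\langle a,\psi\rangle|\le C[a]_{2r}\,r^{1/2}\big(\|\psi\|+r\|\nabla\psi\|\big). \tag{2.4}$$
In the half-space, use even reflection in place of $E$ here.

## 3. Weighted resolvent estimates

Fix $x\in\overline\Omega$ and $0<\rho\le1$. Define on $\overline\Omega$
$$w(y)=1+\frac{|y-x|}{\rho},\qquad \zeta(y)=\operatorname{dist}\big(y,\partial\Omega\cup B(x,\rho)\big),\qquad \ell=\rho+\zeta.$$
Then $\ell$ is 1-Lipschitz and $\rho\le\ell\le\rho w$. For $M\ge1$ let $m=\min(w,M)^{7/5}$, so that $|\nabla m|\le Cm/(\rho w)$. All constants are independent of $x$, $\rho$ and $M$.

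**Lemma 3.1.** For $f\in L^2(\Omega)$, we have $\|m^{-1}\mathbb Qf\|\le C\|m^{-1}f\|$.

*Proof.* We first show that if $f=0$ on $\Omega(x,R)$, then
$$\sup_{\Omega(x,R/2)}|\mathbb Qf|\le CR^{-3/2}\|f\|. \tag{3.1}$$
Write $\mathbb Qf=\nabla\Phi$. In $\Omega(x,R)$ we have $\nabla\Phi=-\mathbb Pf$. So $\Phi$ is harmonic there, with $\partial_n\Phi=0$ on the wall. The local gradient estimate for the Neumann problem gives
$$|\nabla\Phi(y)|\le Cs^{-3/2}\|\nabla\Phi\|_{L^2(\Omega(y,s))},\qquad y\in\Omega(x,R/2),\quad s=\min(1,R/2).$$
This proves (3.1) for bounded $R$, and hence for bounded domains. In the half-space, reflection permits $s=R/2$ for all $R$.

In a cylinder, assume $x_3=0$ and $R\ge8+4\operatorname{diam}\Sigma$. For $|z|<3R/4$, the zero flux of $\mathbb Pf$ gives $\int_\Sigma\partial_3\Phi(\cdot,z)=0$. Let $e(z)=\int_{\Sigma\times(-z,z)}|\nabla\Phi|^2$, and let $\bar\Phi$ be the cross-sectional mean of $\Phi$. Poincaré's inequality on $\Sigma$ gives the Saint-Venant inequality
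$$e(z)=\Big[\int_\Sigma(\Phi-\bar\Phi)\,\partial_3\Phi\Big]_{-z}^{z}\le Ce'(z),\qquad 0<z<3R/4.$$
Thus $e(5R/8)\le \exp(-cR)\|f\|^2$. The gradient estimate now yields (3.1).

We finish with the dyadic argument for power weights (cf. [S1]). Let $\Omega_j=\{2^j\le w<2^{j+1}\}$ for $j\ge0$. By (3.1), self-adjointness and $\|\mathbb Q\|\le1$,
$$\|1_{\Omega_j}\mathbb Q1_{\Omega_k}\|_{L^2\to L^2}\le C2^{-3|j-k|/2}.$$
The values of $m$ on $\Omega_j$ and $\Omega_k$ differ by a factor of at most $C2^{7|j-k|/5}$. Since $7/5<3/2$, Young's inequality for sequences proves the lemma. ∎

**Lemma 3.2.** There is $\delta\in(0,1)$ with the following property. Suppose $|\arg\lambda|\le3\pi/4$ and $h:=|\lambda|^{-1/2}\le\delta\rho$. Let $f\in L^2$ vanish outside $\Omega(x,\rho)$, and put $u=(\lambda+A)^{-1}\mathbb Pf$. Then
$$\|w^{7/5}u\|+h\|w^{7/5}\nabla u\|+\|w^{7/5}\zeta\nabla u\|\le Ch^2\|f\|.$$

*Proof.* **Step 1: a test field.** Let $J=h^{-1}\|mu\|+\|m\nabla u\|$, which is finite, and let $g=\mathbb Q(m^2u)$. Then
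$$\operatorname{curl}g=0,\qquad \operatorname{div}g=2m\nabla m\cdot u,\qquad g\cdot n=0.$$
Lemma 3.1, followed by (F2) for $m^{-1}g$, gives
$$\|m^{-1}g\|\le ChJ,\qquad \|m^{-1}g\|_{H^1}+\|m^{-1}\nabla g\|\le C\rho^{-1}hJ\le C\delta J. \tag{3.2}$$

For (N) and (S) put $z=0$. For (D) we must correct the trace of $g$. Take $\delta\le r_0$. Choose cutoffs $\chi_j$ supported in balls $B(y_j,h)$, $y_j\in\partial\Omega$, such that $\sum\chi_j=1$ on $\partial\Omega$, $|\nabla\chi_j|\le C/h$, and the balls $B(y_j,C_0h)$ have bounded overlap. Put
$$z=\sum_j\big(\chi_jg-\mathcal R(\chi_jg)\big).$$
Then $z\in H^1\cap L^2_\sigma$ and $z=g$ on $\partial\Omega$. The weight $m$ is comparable to a constant on each ball. So (F3), (F1) and (3.2) give
$$h^{-1}\|m^{-1}z\|+\|m^{-1}\nabla z\|\le C\big(h^{-1}\|m^{-1}g\|_{L^2(d<h)}+\|m^{-1}\nabla g\|\big)\le C\delta^{1/2}J. \tag{3.3}$$
In all cases $\varphi=m^2u-g+z$ belongs to $V$, and $h^{-1}\|m^{-1}\varphi\|+\|m^{-1}\varphi\|_{H^1}\le CJ$.

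**Step 2: the energy estimate.** Insert $\varphi$ into $\lambda(u,\varphi)+\mathcal E(u,\varphi)=(f,\varphi)$. We have $(u,g)=0$. By (F1), the boundary integral is at most $ChJ^2\le C\delta J^2$. The term in which the derivative falls on $m^2$ is at most $C\delta J^2$. With (3.2) and (3.3) we obtain
$$cJ^2\le\big|\lambda\|mu\|^2+\|m\nabla u\|^2\big|\le C\delta^{1/2}J^2+Ch\|mf\|J.$$
Since $\|mf\|\le C\|f\|$, a small fixed $\delta$ gives $J\le Ch\|f\|$.

**Step 3: the gain away from the wall.** By (F4), $\omega=\operatorname{curl}u$ lies in $H^1$ and satisfies $\lambda\omega-\Delta\omega=\operatorname{curl}f$. Let $\eta=m\min(\zeta,M)$. This function is bounded and Lipschitz, and it vanishes on $\partial\Omega$ and on $\Omega(x,\rho)$. Also $|\nabla\eta|\le Cm$, because $\zeta\le\rho w$. Testing with $\eta^2\omega\in H_0^1$ gives
$$|\lambda|\|\eta\omega\|^2+\|\eta\nabla\omega\|^2\le C\|\eta\nabla\omega\|\|m\omega\|.$$
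Hence $\|\eta\omega\|\le ChJ$. Since $\eta u\in H_0^1$, we have $\|\nabla(\eta u)\|^2=\|\operatorname{curl}(\eta u)\|^2+\|\operatorname{div}(\eta u)\|^2$. Therefore
$$\|\eta\nabla u\|\le C(\|\eta\omega\|+\|mu\|)\le ChJ\le Ch^2\|f\|.$$
Let $M\to\infty$. ∎

Now take $t=\rho^2$ and use
$$\partial_t^lS(t)=\frac1{2\pi i}\int\lambda^le^{\lambda t}(\lambda+A)^{-1}\mathbb P\,d\lambda,$$
where the contour is the boundary of $\{|\arg\lambda|<3\pi/4,\ |\lambda|>\delta^{-2}/t\}$. For $f$ vanishing outside $\Omega(x,\rho)$, Lemma 3.2 gives
$$\|w^{7/5}t^l\partial_t^lS(t)f\|+\|w^{7/5}\ell\,\nabla t^l\partial_t^lS(t)f\|\le C\|f\|. \tag{3.4}$$

## 4. The Green tensor

Let $0<t\le1$ and $\rho=\sqrt t$. By (2.2) and (2.3), there are real fields $G_t^{x,i}\in L^2_\sigma$ with
$$(S(t)f)_i(x)=(f,G^{x,i}_t),\qquad \|G_t^{x,i}\|\le C\rho^{-3/2}.$$
We omit the index $i$. Self-adjointness gives $G^x_{t+s}=S(s)G^x_t$, which also defines $G^x_t$ for $t>1$. In particular, $G^x_t(y)$ is smooth in $(t,y)$ and continuous in all variables, and for $t\le1$
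$$\|t^l\partial_t^lG_t^x\|_{H^k_\rho}\le C\rho^{-3/2}. \tag{4.1}$$
Define
$$\Gamma_l(y)=\sup\big\{t^l|\nabla\partial_\tau^lG^x_\tau(y')|:\ t/2\le\tau\le t,\ y'\in\Omega(y,\rho)\big\}.$$

**Proposition 4.1.** For $l\ge0$ and $r\ge0$,
$$\|w^{5/4}t^l\partial_t^lG_t^x\|+\|w^{5/4}\ell\,\Gamma_l\|\le C\rho^{-3/2}, \tag{4.2}$$
$$\int_{\Omega\setminus B(x,r)}\Gamma_l\,dy\le C\rho^{-1}(1+r/\rho)^{-1/4}. \tag{4.3}$$

*Proof.* Let $(\mathsf D,W)$ be either $(I,w^{7/5})$ or $(\rho\nabla,w^{7/5}\ell/\rho)$. Put $U=\mathsf D\,t^l\partial_t^lS(t)$ and $\psi=\mathsf D\,t^l\partial_t^lG^x_t$. Factoring $S(t/2)$ out of $U$ shows that
$$(U^*g)_i(x)=(g,\psi),\qquad \|U^*g\|_{H^k_\rho}\le C\|g\|.$$

If $g$ vanishes outside $\{W\ge\sigma\}$, then (3.4) and duality give $\|U^*g\|_{L^2(\Omega(x,\rho))}\le C\sigma^{-1}\|g\|$. Applying (2.3) to $U^*g$, we get
$$\|\psi\|_{L^2(W\ge\sigma)}\le C\rho^{-3/2}\sigma^{-\theta},\qquad\sigma\ge1,$$
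with $\theta$ as close to 1 as we wish. Since $W\ge1$, summing over dyadic $\sigma$ gives $\|W^\theta\psi\|\le C\rho^{-3/2}$ for every $\theta<1$.

Next let $\psi^\sharp(y)=\sup_{\Omega(y,2\rho)}|\psi|$. By (2.3), $(\psi^\sharp)^2\le Cq_0^\theta q_k^{1-\theta}$, where
$$q_j(y)=\rho^{-3}\|\psi\|^2_{H^j_\rho(\Omega(y,3\rho))}.$$
The weight $W$ is comparable to a constant on balls of radius $3\rho$. Hölder's inequality, Fubini's theorem and (4.1) therefore give
$$\int W^{2\theta^2}(\psi^\sharp)^2\le C\Big(\int W^{2\theta}q_0\Big)^\theta\Big(\int q_k\Big)^{1-\theta}\le C\rho^{-3}.$$

Choose $\theta^2\ge15/16$. For the first pair this gives the first term of (4.2). For the second pair, $\ell/\rho\le w$ implies $W^{15/16}\ge w^{5/4}\ell/\rho$. This gives the second term of (4.2), apart from the supremum over $\tau$. To include that supremum, use
$$\sup_{[t/2,t]}|f|\le|f(t)|+\int_{t/2}^t|f'|\,d\tau$$
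and the bounds for $l$ and $l+1$. The weights belonging to $\tau\in[t/2,t]$ are comparable to those belonging to $t$.

For (4.3), note that $\ell^{-2}\le(\rho+d)^{-2}+|y-x|^{-2}$. A dyadic decomposition in $d$ and (2.1) give
$$\int_{\{w<2^k\}}\ell^{-2}\,dy\le C4^k\rho. \tag{4.4}$$
By Cauchy–Schwarz, (4.2) and (4.4), the integral of $\Gamma_l$ over $\{2^k\le w<2^{k+1}\}$ is at most
$$C\rho^{-3/2}\,2^{-5k/4}\,2^k\rho^{1/2}=C\rho^{-1}2^{-k/4}.$$
Sum over the $k$ with $2^{k+1}>1+r/\rho$. ∎

## 5. The linear and bilinear estimates

In this section $0<T\le1$, and constants do not depend on $T$.

### 5.1 The free evolution

For $a\in\mathcal B$ set
$$\|a\|_{(T)}=\sup_{r>0}\,(1+r/\sqrt T)^{-1/8}[a]_r\le[a]_\infty.$$
If $a$ has compact support, it defines an element of the dual space $V'$. The usual extension of the semigroup to $V'$ is then $(S(t)a)_i(x)=\langle a,G^{x,i}_t\rangle$. For general $a\in\mathcal B$ we define
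$$S(t)a=\lim_{N\to\infty}S(t)(\chi_{0,N}a).$$

**Proposition 5.1.** The limit exists locally uniformly for $0<t\le1$, together with all time derivatives. If $a$ vanishes on $B(x,r)$, where $r\ge0$, then
$$|\partial_t^lS(t)a(x)|\le Ct^{-l-1/2}(1+r/\sqrt t)^{-1/8}\|a\|_{(T)},\qquad 0<t\le T. \tag{5.1}$$
Moreover, $\|S(\cdot)a\|_{X_T}\le C\|a\|_{(T)}$.

*Proof.* First let $a$ have compact support. Put $\rho=\sqrt t$ and $\psi=t^l\partial_t^lG^x_t$.

Choose a maximal family of points $y_j\in\overline\Omega$ such that the balls $B(y_j,\ell_j/100)$ are disjoint, where $\ell_j=\ell(y_j)$. Since $\ell$ is 1-Lipschitz, the balls $B(y_j,\ell_j/4)$ cover $\overline\Omega$, and the balls $B_j=B(y_j,\ell_j/2)$ have bounded overlap. On $B_j\cap\Omega$, both $\ell$ and $w$ are within a factor 2 of their values at $y_j$.

Take a subordinate partition of unity $\chi_j$ on $\overline\Omega$ with $|\nabla\chi_j|\le C/\ell_j$. By (2.4),
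$$|\langle a,\chi_j\psi\rangle|\le C[a]_{\ell_j}\,\ell_j^{1/2}\,\big\||\psi|+\ell|\nabla\psi|\big\|_{L^2(B_j\cap\Omega)}.$$
Let $I_k=\{j:2^k\le w(y_j)<2^{k+1}\}$. For $j\in I_k$ we have $\ell_j\le2^{k+1}\rho$. By (2.1) and (4.4),
$$\sum_{j\in I_k}\ell_j\le C\int_{\{w<2^{k+2}\}}\ell^{-2}\le C4^k\rho.$$
Cauchy–Schwarz and (4.2) now give
$$\sum_{j\in I_k}|\langle a,\chi_j\psi\rangle|\le C\rho^{-1}2^{-k/4}[a]_{2^{k+1}\rho}\le C\rho^{-1}2^{-k/8}\|a\|_{(T)}.$$
Only those $k$ with $2^{k+2}\rho\ge r$ contribute. This proves (5.1) for compactly supported $a$.

Apply this bound to $(\chi_{0,N}-\chi_{0,N'})a$ and use Lemma 2.1(3). It follows that the limit exists and that (5.1) holds for all $a\in\mathcal B$. The case $r=l=0$ bounds the first part of the $X_T$ norm.

For the second part, fix $x_0\in\overline\Omega$ and $r^2\le T$, and put $a_1=\chi_{x_0,2r}a$. Testing $a$ against $\chi_{x_0,2r}E\varphi$ gives $\|a_1\|_{V'}\le Cr^{3/2}[a]_{4r}$. By the spectral theorem,
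$$\int_0^1\|S(t)a_1\|^2dt\le C\|a_1\|_{V'}^2\le Cr^3\|a\|_{(T)}^2.$$
On $\Omega(x_0,r)$, (5.1) gives $|S(t)(a-a_1)|^2\le Ct^{-1}(\sqrt t/r)^{1/4}\|a\|_{(T)}^2$. The integral of this over $\Omega(x_0,r)\times(0,r^2)$ is also at most $Cr^3\|a\|^2_{(T)}$. ∎

### 5.2 The Duhamel term

Define
$$(\mathcal K(t)F)_i(x)=\int_\Omega F:\nabla G^{x,i}_t\,dy,\qquad \mathcal IF(t)=\int_0^t\mathcal K(t-s)F(s)\,ds.$$
By (4.3), (2.2) and the Riesz–Thorin theorem,
$$\|\partial_t^l\mathcal K(t)\|_{L^q\to L^q}\le C_lt^{-l-1/2},\qquad 2\le q\le\infty,\quad 0<t\le1. \tag{5.2}$$
Set
$$\|F\|_{Y_T}=\sup_{0<t<T}t\|F(t)\|_\infty+\sup_{x\in\overline\Omega,\ r^2\le T}r^{-3}\int_0^{r^2}\!\!\int_{\Omega(x,r)}|F|.$$
Then $\|u\otimes v\|_{Y_T}\le\|u\|_{X_T}\|v\|_{X_T}$.

**Lemma 5.2.** Let $0<\tau\le T$, and let $\psi\in H^1(0,\tau;L^2)\cap L^2(0,\tau;H^2)$ satisfy $\psi(\tau)=0$. Then
$$\int_0^\tau\!\!\int_\Omega|F||\nabla\psi|^2\le C\|F\|_{Y_T}L^2,\qquad L:=\|\partial_t\psi\|_{L^2_tL^2_x}+\|\psi\|_{L^2_tH^2_x}.$$

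*Proof.* Extend $\psi$ to $\mathbb R^3$ by $E$, and extend $F$ by zero. In this proof all norms are over $\mathbb R^3$. Put $\psi_0=\psi(0)$. Then
$$\|\nabla\psi_0\|^2=2\int_0^\tau(\partial_t\psi,\Delta\psi)\,dt\le CL^2.$$
Write $\psi=e^{t\Delta}\psi_0+\psi_1$.

By a covering argument, the measure $1_{\{t<\tau\}}|F|\,dy\,dt$ gives mass at most $Cr^3\|F\|_{Y_T}$ to every box $B(z,r)\times(0,r^2)$. Carleson's embedding theorem [S2, Ch. II, §2] therefore gives
$$\int_0^\tau\!\!\int|F||e^{t\Delta}\nabla\psi_0|^2\le C\|F\|_{Y_T}\|\nabla\psi_0\|^2.$$

The remainder satisfies $\psi_1(0)=0$ and $\|\partial_t\psi_1\|_{L^2_{t,x}}+\|\Delta\psi_1\|_{L^2_{t,x}}\le CL$. Hardy's inequality in time gives
$$\int_0^\tau\|\nabla\psi_1\|^2\frac{dt}t\le\|\psi_1/t\|_{L^2_{t,x}}\|\Delta\psi_1\|_{L^2_{t,x}}\le CL^2.$$
Since $|F|\le\|F\|_{Y_T}/t$, the lemma follows. ∎

**Proposition 5.3.** For $F\in Y_T$ the integral defining $\mathcal IF$ converges absolutely, and $\|\mathcal IF\|_{X_T}\le C\|F\|_{Y_T}$.

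*Proof.* Normalize $\|F\|_{Y_T}=1$. Suppose $F(\cdot,s)$ vanishes on $\Omega(x,r)$ for all $s$, where $r\ge0$. Let $\rho=\sqrt t$. For $s<t/2$, the definition of $\Gamma_l$ and (2.1) give
$$t^l|\nabla\partial_t^lG^x_{t-s}(y')|\le C\rho^{-3}\int_{\Omega(y',\rho)}\Gamma_l(y)\,dy.$$
Multiply by $|F(y',s)|$ and integrate. Fubini's theorem, the Carleson bound on $F$ and (4.3) give
$$\int_0^{t/2}\!\!\int_\Omega|F||\nabla\partial_t^lG^x_{t-s}|\le Ct^{-l}\int_{|y-x|\ge r-\rho}\Gamma_l\le Ct^{-l-1/2}(1+r/\sqrt t)^{-1/4}. \tag{5.3}$$
For $t/2<s<t$, use $|F|\le2/t$ and (4.3) at time $t-s$. Together these give absolute convergence and
$$|\mathcal IF(x,t)|\le Ct^{-1/2}(1+r/\sqrt t)^{-1/4}. \tag{5.4}$$
The case $r=0$ bounds the first part of the $X_T$ norm.

Now fix $x_0\in\overline\Omega$ and $\tau=r^2\le T$, and put $F_1=1_{B(x_0,2r)}F$. By (5.4), the integral of $|\mathcal I(F-F_1)|^2$ over $\Omega(x_0,r)\times(0,\tau)$ is at most $Cr^3$.

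For $F_1$ we argue by duality. Let $g\in C_c^\infty(\Omega\times(0,\tau))$ have $L^2$ norm 1, and put
$$\psi(s)=\int_s^\tau S(t-s)g(t)\,dt.$$
Then $-\partial_s\psi+A\psi=\mathbb Pg$ and $\psi(\tau)=0$. Testing with $A\psi$ and using $D(A)\subset H^2$ shows that $L\le C$ in Lemma 5.2. Hence, integrating over $\Omega\times(0,\tau)$,
$$\Big|\iint\mathcal IF_1\cdot g\Big|=\Big|\iint F_1:\nabla\psi\Big|\le\Big(\iint|F_1|\Big)^{1/2}\Big(\iint|F||\nabla\psi|^2\Big)^{1/2}\le Cr^{3/2}.$$
Thus $\iint|\mathcal IF_1|^2\le Cr^3$. ∎

## 6. Proof of Theorem 1

Put $b=a-P$.

**Step 1: existence and uniqueness.** By Proposition 5.3 and (5.2), there is $C_1$ such that, for $T\le1$ and $2\le q\le\infty$,
$$\|\mathcal I(u\otimes v)\|_{X_T}\le C_1\|u\|_{X_T}\|v\|_{X_T},\qquad \|\mathcal I(u\otimes v)\|_{L^\infty_tL^q_x}\le C_1\|u\|_{X_T}\|v\|_{L^\infty_tL^q_x}. \tag{6.1}$$
Let $\varepsilon_1=1/(4C_1)$. Lemma 2.1 gives $[P]_r\le C\min(r,1)[a]_\infty$. So Proposition 5.1 yields
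$$\|P+Sb\|_{X_T}\le C\big([a]_R+(T/R^2)^{1/16}[a]_\infty\big). \tag{6.2}$$
Choose $\varepsilon$ and $c\le1$ so that the right side is at most $\varepsilon_1/2$. Then (1.2) is a contraction, with constant $1/2$, on the ball of radius $\varepsilon_1$ in $X_T$. This gives existence and Lipschitz dependence. It also gives $\|u\|_{X_\tau}\le2\|P+Sb\|_{X_\tau}$ for $\tau\le T$.

By (6.1), two solutions in the stated class agree on a short initial interval. After that both are bounded, so they agree by (5.2) and the singular Gronwall inequality. This proves part 1.

**Step 2: smoothness in time.** Let $F=u\otimes u$, and fix $0<t_*\le t_0<T$. For $t>t_0$,
$$u(t)=g(t)+\int_{t_0}^t\mathcal K(t-s)(u\otimes u)(s)\,ds,\qquad g=P+Sb+\mathcal I(1_{\{s<t_0\}}F). \tag{6.3}$$
We have $\|\partial_t^lg(t)\|_\infty\le M_l(t-t_0)^{-l}$, with $M_l$ independent of $t_0\ge t_*$. This follows from (5.1), from (5.3) for $s<t_*/2$, and from (5.2) for $t_*/2<s<t_0$.

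Write $\sigma=t-t_0$. Let $Z_k$ be the space of $v\in C^k((0,\tau];L^\infty)$ with
$$\max_{l\le k}\,\sup_\sigma\|(\sigma\partial_\sigma)^lv\|_\infty<\infty.$$
The bilinear map in (6.3) is
$$(v,v')\mapsto\int_0^1\sigma\mathcal K(\sigma(1-\theta))\,(v\otimes v')(\sigma\theta)\,d\theta.$$
By the Leibniz rule and (5.2), its norm on $Z_k$ is at most $C_k\tau^{1/2}$.

So (6.3) has a solution in $Z_k$ with $\tau=\min(\tau_k,T-t_0)$, where $\tau_k>0$ is independent of $t_0\ge t_*$. Bounded solutions of (6.3) are unique, so this solution is $u$. Hence $u$ and $F$ belong to $C^\infty((0,T];L^\infty)$.

**Step 3: the weak equation.** Put $v=u-P$ and
$$b_N=\chi_{0,N}b,\qquad F_N=1_{\{|y|<N,\ s>1/N\}}F,\qquad v_N=Sb_N+\mathcal IF_N.$$
By Section 5, $|v_N|\le Mt^{-1/2}$ with $M$ independent of $N$, and $v_N\to v$ pointwise. For $t\ge t_*$ and $N>2/t_*$, write
$$\mathcal IF_N(t)=\int_0^{t_*/2}\mathcal K(t-s)F_N(s)\,ds+\int_0^{t-t_*/2}\mathcal K(s)F_N(t-s)\,ds.$$
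By Step 2 and (5.1)–(5.3), each $\partial_t^lv_N$ is bounded on $\Omega\times[t_*,T]$, uniformly in $N$. It follows that $\partial_t^lv_N\to\partial_t^lv$ pointwise.

We have $b_N\in V'$ and $F_N\in L^\infty_tL^2_x$, and $F_N$ is smooth in time for $t>1/N$. The semigroup is analytic on $V'$, where its generator has domain $V$. Hence $v_N\in C([0,T];V')\cap C^\infty((1/N,T];V)$, and
$$\mathcal E(\partial_t^lv_N,\varphi)=-(\partial_t^{l+1}v_N,\varphi)+(\partial_t^lF_N,\nabla\varphi),\qquad\varphi\in V. \tag{6.4}$$

Fix $t\ge t_*$. Let $z=\partial_t^lv_N(t)$ and $H=\sup_y\|\nabla z\|_{L^2(\Omega(y,r_0/2))}$, which is finite. Let $M'$ be a uniform bound for $|z|$, $|\partial_t^{l+1}v_N|$ and $|\partial_t^lF_N|$. Test (6.4) with
$$\varphi=\chi_{y,r_0/2}z-\mathcal R(\chi_{y,r_0/2}z).$$
Since $\operatorname{div}z=0$, the correction has $H^1$ norm at most $CM'$. Taking the supremum over $y\in\overline\Omega$ gives $H^2\le CM'(H+M')$. So $H\le CM'$.

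We may therefore pass to the limit weakly in $H^1_{\rm loc}$. All $\partial_t^lv$ are bounded in $H^1_{\rm uloc}$ on $[t_*,T]$. They are divergence-free and tangential, have zero trace in case (D), and have zero flux in a cylinder.

For $\varphi\in V$ of bounded support, $\mathcal E(P,\varphi)=-(\Delta P,\varphi)=0$, because $\Delta P$ is a constant multiple of $e_3$ and $\varphi$ has zero flux. Using $u\cdot n=0$ to integrate by parts, we conclude that
$$\mathcal E(\partial_t^lu,\varphi)=-\big(\partial_t^{l+1}u+\operatorname{div}\partial_t^l(u\otimes u),\varphi\big). \tag{6.5}$$

**Step 4: smoothness in space.** Suppose all $\partial_t^lu$ are bounded in $H^k_{\rm uloc}$ on $[t_*,T]$, for some $k\ge1$. Since $H^k_{\rm uloc}\cap L^\infty$ is an algebra, the forcing in (6.5) is bounded in $H^{k-1}_{\rm uloc}$. By (F4), all $\partial_t^lu$ are then bounded in $H^{k+1}_{\rm uloc}$.

By induction, $u\in C^\infty(\overline\Omega\times(0,T])$. Fact (F4) also gives the boundary condition and a pressure. The pressure gradient is smooth by the equation, so $p$ is smooth once it is normalized to vanish at a fixed point.

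**Step 5: the initial value.** Let $\varphi$ be as in part 2. Then $\varphi\in D(A)$ and $A\varphi=-\mathbb P\Delta\varphi$. Hence
$$(v_N(t),\varphi)=\langle b_N,\varphi\rangle+\int_0^t\big[(v_N,\Delta\varphi)+(F_N,\nabla\varphi)\big]ds.$$
Recall that $|v_N|\le Ms^{-1/2}$ and that $F$ is locally integrable up to $s=0$. Let $N\to\infty$ by dominated convergence, and then let $t\to0$. This completes part 2.

**Step 6: Abe's data.** Let $a\in L^q_\sigma$ with $3\le q<\infty$, in the setting of [A]. Then $P=0$. Lemma 2.1 gives $[a]_\infty\le C\|a\|_{L^q}$, and $[a]_R\to0$ as $R\to0$. By (6.2), $\|u\|_{X_\tau}\to0$ as $\tau\to0$.

The Stokes operator generates a $C_0$-semigroup on $L^q_\sigma$ [A, Lemma 4.2]. It agrees with $S(t)$ on $C^\infty_{c,\sigma}$, and hence on $L^q_\sigma$ by density.

By (6.1), the Picard iterates are bounded in $L^\infty(0,T;L^q)$, and therefore so is $u$. Thus $\|F(s)\|_{L^q}=o(s^{-1/2})$. By (5.2), $\mathcal IF$ belongs to $C([0,T];L^q)$ and vanishes at $t=0$. This proves part 3. ∎

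## 7. Proof of Theorem 2

**Part (b).** The half-space, the conditions (D) and (N), and the norm $[\cdot]_\infty$ are invariant under the scaling $a\mapsto\lambda a(\lambda\,\cdot)$. So the estimates of Section 5 hold for all $T$ with the same constants. The contraction argument works in $X_\infty$, and Steps 2–5 of Section 6 apply on every finite interval.

The rest of this section proves part (a).

**Step 1: the spectral gap.** For (D), $\mu>0$ by Poincaré's inequality.

For (S) with $\gamma>0$, apply Korn's inequality and compactness on $\Omega$, or on each piece $\Sigma\times(j,j+1)$. A rigid motion that vanishes on the wall is zero, so $\mu>0$.

For (N) in a cylinder, write $u=(u',u_3)$. Since $\Lambda e_3=0$,
$$\mathcal E(u,u)=\|\nabla u_3\|^2+\|\partial_3u'\|^2+\|\partial_1u_2-\partial_2u_1\|^2+\|\partial_1u_1+\partial_2u_2\|^2.$$
The first term controls $\|u_3\|^2$, because the flux is zero. The last two terms control $\|u'\|^2$, because a simply connected $\Sigma$ carries no nonzero tangential field with zero curl and divergence.

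**Step 2: exponential decay in $L^\infty$.** We adapt a spectral radius argument of Brandenburg [Br]. Let $G_t(x,y)$ be the matrix kernel of $S(t)$, measured in the operator norm. Put
$$\mathcal N_0(t)=\sup_x\int_\Omega|G_t(x,y)|\,dy,\qquad \mathcal N(t)=\sup_x\int_\Omega|G_t(x,y)|(1+|x-y|)^{1/2}dy.$$
In our domains $|\Omega(x,r)|\le Cr$ for all $r>0$. So (4.2) and Cauchy–Schwarz show that $\mathcal N$ is bounded on $[1/2,1]$.

The weight $(1+|x-y|)^{1/2}$ is both submultiplicative and subadditive. The semigroup law therefore gives
$$\mathcal N(t+s)\le\mathcal N(t)\mathcal N(s),\qquad \mathcal N(2t)\le2\mathcal N(t)\mathcal N_0(t).$$
For $t\ge1$ we have $\|G^x_t\|\le Ce^{-\mu t}$. Splitting the integral at $|x-y|=r$ gives
$$\mathcal N_0(t)\le Cr^{1/2}e^{-\mu t}+r^{-1/2}\mathcal N(t).$$
Optimizing in $r$, we obtain $\mathcal N(2t)\le Ce^{-\mu t/2}\mathcal N(t)^{3/2}$.

Thus the numbers $M_j=e^{\mu2^j}\mathcal N(2^j)$ satisfy $M_{j+1}\le CM_j^{3/2}$. Hence $\log M_j\le C(3/2)^j=o(2^j)$. Fix $\nu'\in(\nu,\mu)$. For some $j$ we then have $\mathcal N(2^j)\le e^{-\nu'2^j}$, and submultiplicativity gives
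$$\|S(t)\|_{L^\infty\to L^\infty}\le\mathcal N(t)\le Ce^{-\nu't},\qquad t\ge\tfrac12. \tag{7.1}$$

These integral operators are continuous under bounded pointwise convergence. By truncation, the identities
$$S(t+s)a=S(t)S(s)a,\qquad \mathcal K(t+s)=S(t)\mathcal K(s)\qquad(t\ge\tfrac12,\ s>0)$$
extend to $a\in\mathcal B$ and to $L^\infty$ respectively. So (1.2) makes sense for all times, and
$$\|\mathcal K(t)\|_{L^\infty\to L^\infty}\le C(1+t^{-1/2})e^{-\nu't},\qquad t>0. \tag{7.2}$$
The same identities extend the bounds used in Steps 2–5 of Section 6 to every finite interval. Mild solutions are therefore smooth for as long as they exist.

**Step 3: the global solution.** We have $\mathcal K(t)(P\otimes P)=0$, by integration in $y_3$. So $v=u-P$ must solve
$$v=Sb+\mathcal I\,Q(v),\qquad Q(v)=v\otimes v+P\otimes v+v\otimes P.$$
If $[a]_\infty$ is small, (6.2) with $R=T=1$ gives a solution on $(0,1]$. By (6.1) and absorption,
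$$\|v\|_{X_1}+\|Q(v)\|_{Y_1}\le C[b]_\infty.$$

For $t\ge1/2$ the equation reads
$$v(t)=g(t)+\int_{1/2}^t\mathcal K(t-s)Q(v(s))\,ds,\qquad g=Sb+\mathcal I(1_{\{s<1/2\}}Q(v)).$$
By Section 5, $\|g(t)\|_\infty\le C[b]_\infty$ on $[1/2,1]$. For $t\ge1$ we have $g(t)=S(t-\frac12)g(\frac12)$. So (7.1) gives $\|g\|_*\le C[b]_\infty$, where
$$\|g\|_*=\sup_{t\ge1/2}e^{\nu t}\|g(t)\|_\infty.$$

By (7.2), the integral term has norm at most $C(\|v\|_*+\|P\|_\infty)\|v\|_*$, and it satisfies the corresponding difference estimate. For small $[a]_\infty$, contraction gives a global solution with $\|v\|_*\le C[b]_\infty$. It agrees with the local solution by uniqueness of bounded solutions. This proves the decay estimate.

**Step 4: arbitrary flux for (N).** Here $P=\beta e_3$ is constant. Let $v$ be the global solution with the small zero-flux datum $b$, and let $v_N$, $F_N$ be its approximations from Section 6. A tilde denotes evaluation at $(x-\beta te_3,t)$.

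Axial translations preserve $V$ and $\mathcal E$. So $\tilde v_N$ solves the weak Stokes equation with datum $b_N$ and forcing
$$\varphi\mapsto(\tilde F_N,\nabla\varphi)+\beta(\tilde v_N,\partial_3\varphi)=(\tilde F_N+P\otimes\tilde v_N+\tilde v_N\otimes P,\nabla\varphi),$$
where we used $(\tilde v_N,\nabla\varphi_3)=0$. Apply Duhamel's formula and let $N\to\infty$. This gives $\tilde v=Sb+\mathcal I\,Q(\tilde v)$.

On a box of height $r^2$ the translation is at most $|\beta|r^2$. Hence $\tilde v\in X_T$ for every finite $T$, and $\lim_{\tau\to0}\|P+\tilde v\|_{X_\tau}\le C[b]_\infty$ with $C$ independent of $\beta$. So $u=P+\tilde v$ is a global mild solution in the uniqueness class of Theorem 1. It satisfies the decay estimate because $\|\tilde v(t)\|_\infty=\|v(t)\|_\infty$. ∎

## References

- [A] K. Abe, *The Navier–Stokes equations with the Neumann boundary condition in an infinite cylinder*, arXiv:1806.04809.
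- [AGSS] K. Abe, Y. Giga, K. Schade, T. Suzuki, *On the Stokes resolvent estimates for cylindrical domains*, J. Evol. Equ. 17 (2017).
- [ADN] S. Agmon, A. Douglis, L. Nirenberg, *Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II*, Comm. Pure Appl. Math. 17 (1964).
- [Am] H. Amann, *On the strong solvability of the Navier–Stokes equations*, J. Math. Fluid Mech. 2 (2000).
- [AZ] P. Anthony, S. Zelik, *Infinite-energy solutions for the Navier–Stokes equations in a strip revisited*, arXiv:1311.3128.
- [AF] P. Auscher, D. Frey, *On well-posedness of parabolic equations of Navier–Stokes type with $BMO^{-1}$ data*, arXiv:1412.8407.
- [BdV] H. Beirão da Veiga, *Regularity for Stokes and generalized Stokes systems under nonhomogeneous slip-type boundary conditions*, Adv. Differential Equations 9 (2004).
- [BP] J. Bourgain, N. Pavlović, *Ill-posedness of the Navier–Stokes equations in a critical space in 3D*, J. Funct. Anal. 255 (2008).
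- [Br] L. H. Brandenburg, *On identifying the maximal ideals in Banach algebras*, J. Math. Anal. Appl. 50 (1975).
- [CJ] T. Chang, B. J. Jin, *Global well-posedness of the half space problem of the Navier–Stokes equations in critical function spaces of limiting case*, arXiv:2004.06492.
- [CP] M. P. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data*, Invent. Math.
- [FR] R. Farwig, M.-H. Ri, *The resolvent problem and $H^\infty$-calculus of the Stokes operator in unbounded cylinders with several exits to infinity*, J. Evol. Equ. 7 (2007).
- [G] G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.
- [HS] P. Hobus, J. Saal, *Stokes and Navier–Stokes equations subject to partial slip on uniform $C^{2,1}$-domains in $L_q$-spaces*, arXiv:2003.05801.
- [KT] H. Koch, D. Tataru, *Well-posedness for the Navier–Stokes equations*, Adv. Math. 157 (2001).
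- [MMP] Y. Maekawa, H. Miura, C. Prange, *Estimates for the Navier–Stokes equations in the half-space for non localized data*, arXiv:1711.01651.
- [Pi] K. Pileckas, *Solvability in weighted spaces of the three-dimensional Navier–Stokes problem in domains with cylindrical outlets to infinity*, Topol. Methods Nonlinear Anal. 29 (2007).
- [SS] V. A. Solonnikov, V. E. Ščadilov, *On a boundary value problem for a stationary system of Navier–Stokes equations*, Trudy Mat. Inst. Steklov. 125 (1973).
- [S1] E. M. Stein, *Note on singular integrals*, Proc. Amer. Math. Soc. 8 (1957).
- [S2] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993.
- [To] P. Tolksdorf, *On off-diagonal decay properties of the generalized Stokes semigroup with bounded measurable coefficients*, arXiv:2103.03226.
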